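\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bR}{\mathbf R}
\newcommand{\bL}{\mathbf L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cHom}{\mathcal Hom}
\newcommand{\Db}{D^b_{coh}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Coh}{Coh}
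\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gl}{Glue}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Cat}{Cat}
\DeclareMathOperator{\fmod}{mod}

\title[Homotopy finiteness of smooth DG algebras]{Homotopy finiteness of smooth DG algebras with degreewise finite cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a smooth DG algebra over an arbitrary field is homotopically finitely presented if each of its cohomology groups is finite-dimensional or, more generally, finitely generated over a central commutative algebra of finite type. The cohomology may be unbounded in both directions. This extends the theorem of To\"en and Vaqui\'e on smooth and proper DG algebras, and it derives Efimov's theorem on the homotopy finiteness of $\Db(Y)$ from smoothness, without resolution of singularities.

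As an application, for an algebraic stack $\cX$ of finite type with affine diagonal over a perfect field, we show that $\Db(\cX)$ is homotopically finitely presented if and only if $\cX$ is separated. In characteristic zero it is then a quotient of the derived category of a smooth projective variety by a subcategory with one generator.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

There are two standard ways of saying that a DG algebra over a field $k$ is finitely presented. One of them concerns the algebra as a bimodule over itself, and the other concerns the algebra as such.

\begin{defi}\cite{TV}
1) A DG algebra $A$ is smooth if it is a perfect $A\otimes A^{op}$-module. It is proper if $\dim H^*(A)<\infty$.

2) A DG algebra is homotopically finitely presented (hfp) if it is a homotopy retract of a DG algebra obtained from $k$ by successively adjoining finitely many free variables.
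\end{defi}

These properties are Morita invariant, so they apply to DG categories with a generator. To\"en and Vaqui\'e \cite{TV} proved the implications
$$\text{smooth and proper}\ \Longrightarrow\ \text{hfp}\ \Longrightarrow\ \text{smooth}.$$
The second one cannot be reversed, as the field $k(x)$ shows.

The main geometric example is the bounded derived category $\Db(Y)$ of a separated scheme of finite type. It is not proper if $Y$ is singular, but Lunts \cite{L} showed that it is smooth whenever $k$ is perfect. Kontsevich conjectured that it is hfp, and Efimov proved this in characteristic zero in the following strong form.

\begin{theo}\label{th:Efimov}\cite[Theorems 1.4 and 1.8]{Ef1}
If $\operatorname{char}k=0$, then $\Db(Y)$ is hfp for every separated $k$-scheme $Y$ of finite type. Moreover, there are a smooth proper variety $\tilde Y$ and a smooth categorical compactification $\Db(\tilde Y)\to\Db(Y)$.
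\end{theo}

Here a \emph{smooth categorical compactification} of $\cA$ is a functor $\cC\to\cA$, with $\cC$ smooth and proper, which identifies $\cA$ up to direct summands with the quotient of $\cC$ by one object. The proof in \cite{Ef1} goes through Hironaka's theorem and the categorical resolution of Kuznetsov and Lunts \cite{KL}.

We show that homotopy finiteness has a purely algebraic source. Our main result is the following.

\begin{theo}\label{th:main}
Let $k$ be any field, $R$ a finitely generated commutative $k$-algebra, and $A$ a DG $R$-algebra such that $H^i(A)$ is a finitely generated $R$-module for every $i\in\Z$. Then $A$ is hfp over $k$ if and only if it is smooth over $k$.

In particular, every smooth DG algebra with $\dim H^i(A)<\infty$ for all $i$ is hfp.
\end{theo}

Thus, in the theorem of To\"en and Vaqui\'e, properness can be replaced by the condition that the triangulated category of perfect modules is Hom-finite. We do not assume that $H^*(A)$ is bounded on either side, or that it is a finitely generated algebra, or that $A$ is smooth over $R$. The example $A=R=k(x)$ shows that $R$ has to be finitely generated.

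If $Y=\Spec R$, or if $Y$ is proper over $\Spec R$, then the endomorphism algebra of a generator of $\Db(Y)$ satisfies the hypothesis. For such $Y$, Kontsevich's conjecture therefore follows at once from the theorem of Lunts. A local-to-global argument gives a complete answer for stacks.

\begin{theo}\label{th:stacks}
Let $\cX$ be an algebraic stack of finite type over a field $k$, with affine diagonal. Consider the conditions:

(i) $\Db(\cX)$ is hfp;\qquad (ii) $\Db(\cX)$ is smooth;\qquad (iii) $\cX$ is separated.

\noindent Then (i)$\Leftrightarrow$(ii)$\Rightarrow$(iii). If $k$ is perfect, all three conditions are equivalent.
\end{theo}

This includes algebraic spaces, and stacks with wild or non-reduced stabilizers. For wild stacks, resolving singularities does not produce proper categories: in characteristic $p$ the stack $B(\Z/p)$ is smooth and proper, while its derived category is not proper. A consequence for matrix factorizations is given in Corollary \ref{cor:MF}.

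The second assertion of Theorem \ref{th:Efimov} also extends to stacks.

\begin{theo}\label{th:comp}
Let $\cX$ be an algebraic stack of finite type with finite diagonal over a perfect field $k$.

1) If $\operatorname{char}k=0$, then $\Db(\cX)\simeq\Db(\tilde Y)/T$, where $\tilde Y$ is a smooth projective variety and the thick subcategory $T$ is generated by one object.

2) In any characteristic, $\Db(\cX\times\A^1)$ has a smooth categorical compactification by a category with a full exceptional collection.
\end{theo}

\begin{remark}
In positive characteristic we do not prove that $\Db(\cX)$ itself has a smooth categorical compactification. This would not be a formal consequence of homotopy finiteness, see \cite{Ef2}. By Proposition \ref{prop:Wall}, what remains to be checked is a condition on one class in $K_0$.
\end{remark}

Let us outline the proof of Theorem \ref{th:main}. Write $A$ as a union of subalgebras with finitely many cells. It is enough to construct, for each such subalgebra $B_0$, a unit-preserving map of $B_0$-modules from $A$ to a larger one. We start with the identity map of $A$ and keep only its components in degrees between $-N$ and $N$. These involve finitely many elements of $A$, but they fail to form a chain map near the two cuts. Smoothness provides two operators, again involving finitely many elements, which push the two errors away from zero. Summing a geometric series at each end removes the errors, and all terms of the series lie in one finitely generated subalgebra. The separate treatment of two ends by geometric series is borrowed from the theory of finite domination, in particular from Ranicki's criterion in terms of Novikov rings \cite{Ra}.

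The geometric applications use two further ingredients. One is the smoothness theorem of Elagin, Lunts and Schn\"urer \cite{ELS}. The other is the DG version of Wall's finiteness obstruction announced by Efimov in \cite{Ef3}; we include a proof of the form that we need.

Section \ref{sec:criteria} contains general criteria for homotopy finiteness. Theorem \ref{th:main} is proved in Section \ref{sec:main}. Section \ref{sec:coh} treats coherent sheaves and matrix factorizations, and Section \ref{sec:comp} treats compactifications.

\section{Criteria for homotopy finiteness}\label{sec:criteria}

We work in the $\infty$-category $\Cat_k$ of small DG categories up to Morita equivalence. A DG category $\cA$ is identified with its category of perfect modules, and $\Ind\cA$ denotes the category of all modules. Unadorned tensor products are over $k$. In this section all tensor products are derived. We write $\Delta_\cA$ for the diagonal bimodule.

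We use the following standard facts. The hfp categories are the compact objects of $\Cat_k$, and the functor $\cA\otimes-$ commutes with filtered colimits \cite[Section 2]{TV}. A quotient of an hfp category by one object is hfp \cite[Proposition 2.8]{Ef1}. In particular, $\Perf(P)$ is hfp for every open subscheme $P\subset\PP^m$. A smooth category has a generator.

A bimodule $M\in\Ind(\cA^{op}\otimes\cD)$ is the same as a functor $\cA\to\Ind\cD$. We call it \emph{right perfect} if it takes values in $\cD$. The right perfect bimodules form the category $\Fun(\cA,\cD)$ of morphisms in $\Cat_k$ \cite{To}. If $\cA$ is smooth, then every right perfect bimodule is perfect \cite[Section 2]{TV}.

\begin{lemma}\label{lem:Fredholm}
A smooth category $\cA$ is hfp if and only if the following holds. For every filtered system $(\cD_\alpha)_{\alpha\geq0}$ with colimit $\cD$, every perfect bimodule $M_0\in\cA^{op}\otimes\cD_0$ which becomes right perfect over $\cD$ becomes right perfect over some $\cD_\alpha$.
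\end{lemma}

\begin{proof}
The category $\Fun(\cA,\cD)$ is a full subcategory of $\cA^{op}\otimes\cD$, and the latter commutes with filtered colimits. So $\operatorname{colim}\Fun(\cA,\cD_\alpha)\to\Fun(\cA,\cD)$ is fully faithful. The condition says that it is essentially surjective.
\end{proof}

The next criterion replaces the construction of a map of algebras by the construction of a map of one-sided modules.

\begin{prop}\label{prop:criterion}
Let $A$ be a smooth DG algebra which is the union of a directed family of hfp DG subalgebras. Suppose that each member $B_0$ of the family is contained in a member $B$ such that the inclusion $B_0\to B$ factors through $A$ in the derived category of right $B_0$-modules. Then $A$ is hfp.
\end{prop}

\begin{proof}
Since $A$ is smooth, there are a member $B_0$ and a perfect $B_0$-$A$-bimodule $M_0$ with $A\otimes_{B_0}M_0\cong A$. After enlarging $B_0$, we may assume that $1\in H^0(A)$ comes from $H^0(M_0)$. This class defines a map of left modules $B_0\to M_0$. Its cone $C_0$ satisfies $A\otimes_{B_0}C_0=0$.

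The algebra $B_0$ is smooth and $k$ is a field. Hence $C_0=\Delta_{B_0}\otimes_{B_0}C_0$ is, for some $\ell$, a direct summand of an $\ell$-step extension of direct sums of shifts of $B_0$. By induction on the number of steps, any composite of $\ell$ morphisms of left $B_0$-modules which starts at $C_0$ is zero, provided that each of the morphisms is zero on cohomology. This is the ghost lemma, see \cite{Ch}.

Choose $B_0\subset B_1\subset\dots\subset B_\ell$ such that each inclusion is as in the hypothesis, and put $C_i=B_i\otimes_{B_0}C_0$. As a morphism of complexes, $C_i\to C_{i+1}$ factors through $A\otimes_{B_0}C_0=0$. Hence $C_0\to C_\ell$ is zero in the derived category of left $B_0$-modules. By adjunction this morphism corresponds to the identity of $C_\ell$, so $C_\ell=0$.

Thus the bimodule $B_\ell\otimes_{B_0}M_0$ is free of rank one over $B_\ell$. It defines a functor from perfect left $A$-modules to perfect left $B_\ell$-modules, which is right inverse to $A\otimes_{B_\ell}-$. So $A^{op}$ is a retract of $B_\ell^{op}$ in $\Cat_k$, and $A$ is hfp.
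\end{proof}

We also need the well-known fact that compactness is \'etale local. For a $\Perf(S)$-linear category $\cB$ and a morphism $U\to S$, put $\cB_U=\cB\otimes_{\Perf(S)}\Perf(U)$.

\begin{lemma}\label{lem:local}
Let $S$ be a separated algebraic space of finite type, $\cB$ a $\Perf(S)$-linear category, and $j:U\to S$ a surjective \'etale morphism of finite type. If $x\in\Ind\cB$ and $j^*x\in\Ind\cB_U$ is compact, then $x$ is compact.
\end{lemma}

\begin{proof}
We may assume that $U$ is affine. Let $U_r$ be the complement of all the diagonals in the $r$-fold fiber power of $U$ over $S$. It is affine, it is empty for large $r$, and the symmetric group acts on it freely. The alternating \v Cech complex \cite[Cohomology of Algebraic Spaces]{St} is therefore a finite resolution of $\cO_S$ by direct summands of the direct images of the sheaves $\cO_{U_r}$. These direct images have the form $j_*Q$. For each $Q$, the functor
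$$y\mapsto\Hom(x,y\otimes j_*Q)=\Hom(j^*x,j^*y\otimes Q)$$
commutes with direct sums. Hence so does $\Hom(x,-)$.
\end{proof}

\section{DG algebras with degreewise finite cohomology}\label{sec:main}

In this section we prove Theorem \ref{th:main}. One implication is known, so we assume that $A$ is smooth over $k$. We may assume that $R=k[x_1,\dots,x_n]$. We may also assume that $A$ is semi-free over $R$. This means that $A=R\langle z_i\rangle_{i\in I}$, where $R$ is central, $I$ is well ordered, and $dz_i$ involves only earlier variables. In particular, $A$ is an h-projective complex of $R$-modules.

\subsection{Finite subalgebras}

We call a DG subalgebra of $A$ \emph{finite} if it is generated over $R$ by finitely many of the $z_i$. Finite subalgebras form a directed family with union $A$.

\begin{lemma}\label{lem:finite}
A finite subalgebra $B$ is hfp over $k$. Its diagonal bimodule has a finitely generated semi-free resolution over $B\otimes B^{op}$.
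\end{lemma}

\begin{proof}
The algebra $B$ is hfp over $R$. The forgetful functor $\Cat_R\to\Cat_k$ has the right adjoint $\Fun(\Perf(R),-)$, which commutes with filtered colimits because $\Perf(\A^n)$ is hfp. So the forgetful functor preserves compact objects.

The bimodule $B$ is a finite extension of shifts of $B\otimes_RB$, one for the unit and one for each variable. The bimodule $B\otimes_RB$ has a finite Koszul resolution. This proves the second assertion.
\end{proof}

By Proposition \ref{prop:criterion}, the theorem reduces to the following statement.

\begin{prop}\label{prop:key}
For each finite subalgebra $B_0$ there are a finite subalgebra $B\supset B_0$ and a morphism $A\to B$ in the derived category of right $B_0$-modules which takes the class of $1$ to the class of $1$.
\end{prop}

In proving it we are free to enlarge $B_0$. The filtered colimit of the bimodules $A\otimes^{\bL}_BA$ is $A$, which is a compact bimodule. So we may assume that the multiplication $\mu:A\otimes^{\bL}_{B_0}A\to A$ has a section $\delta$ in the derived category of $A$-$A$-bimodules.

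Fix a resolution $P=B_0\otimes L\otimes B_0\to B_0$ as in Lemma \ref{lem:finite}, where $L$ is a finite-dimensional graded vector space. Fix also a cocycle $\xi\in P$ which lifts the class of $1$. Put
$$M=A\otimes_{B_0}P\otimes_{B_0}A=A\otimes L\otimes A,\qquad K=R\otimes L'\otimes A,$$
where $\varepsilon:K\to A$ is the Koszul resolution of $A$ as an $R$-$A$-bimodule. Thus $M$ represents $A\otimes^{\bL}_{B_0}A$, and both $M$ and $K$ are h-projective $R$-$A$-bimodules. From now on we work at the chain level.

\subsection{Tame maps}

Let each of $X,Y$ be one of $M,K$, and write
$$X=U\otimes L_X\otimes A,\qquad Y=U'\otimes L_Y\otimes A,\qquad U,U'\in\{A,R\}.$$
We say that the graded $R$-$A$-subbimodule $X_j=U^j\otimes L_X\otimes A$ is in \emph{position} $j$. So the position is the degree of the left tensor factor, and $K$ is concentrated in position $0$.

By a \emph{map} $f:X\to Y$ we mean a homogeneous homomorphism of graded $R$-$A$-bimodules. The maps form a complex $\Hom(X,Y)$, whose differential we denote by $\partial$. Let $f^{(m)}$ be the sum over $j$ of the components $X_j\to Y_{j-m}$ of $f$. The integers $m$ with $f^{(m)}\neq0$ are the \emph{shifts} of $f$. Each shift of a composite is a sum of shifts of the factors. The shifts of a map $M\to K$ are exactly the positions on which it is non-zero.

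We say that $f$ has \emph{coefficients in} an $R$-submodule $W\subset A$ if
$$f(U\otimes L_X\otimes1)\subset U'\otimes L_Y\otimes W.$$
If $f$ and $g$ have coefficients in $W$ and $W'$, then $fg$ has coefficients in $WW'$. Since $R$ is central, $WW'$ is finitely generated if $W$ and $W'$ are.

\begin{defi}
A map $f:X\to Y$ is tame if

(T1) for each $j$, only finitely many of the $f^{(m)}$ are non-zero on $X_j$;

(T2) each $f^{(m)}$ has coefficients in a finitely generated $R$-submodule of $A$.

\noindent It is bounded if it is tame and has only finitely many shifts.
\end{defi}

A composite of a tame map and a bounded map, in either order, is tame. A bounded map has coefficients in a finite subalgebra. Every homogeneous $A$-$A$-bimodule endomorphism of $M$ is bounded, because it is determined by its values on the finite-dimensional space $1\otimes L\otimes1$.

The differential of $X$ is the sum of the differentials of the two outer factors and of a bounded map which is strictly triangular in a suitable basis of $L_X$. It follows that tame maps form a subcomplex of $\Hom(X,Y)$. The next lemma is the only place where the hypothesis on $H^*(A)$ is used.

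\begin{lemma}\label{lem:tame}
The inclusion of the complex of tame maps into $\Hom(X,Y)$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
We first show that the complex of $R$-modules $A$ is homotopy equivalent to a complex whose terms are finitely generated projective modules. The modules $H^i(A)$ are finitely generated, of projective dimension at most $n$. Choose a complex of finitely generated projective modules with zero differential, and a morphism from it to $A$ which is surjective on cohomology. The cohomology modules of the cone are finitely generated, of projective dimension at most $n-1$. After at most $n$ such steps they are projective, and the next morphism can be chosen to be a quasi-isomorphism. So $A$ is quasi-isomorphic to a finite extension of complexes of the chosen kind. This extension and $A$ are both h-projective, hence they are homotopy equivalent.

Filtering by the bases of $L_X$ and $L_Y$, we reduce the lemma to the analogous assertion for the complex
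$$\Hom_R(U,U'\otimes U''),\qquad U''=A,$$
where $R$ acts on the target through $U'$. This complex and its tame subcomplex make sense for any three complexes of $R$-modules $U,U',U''$. Composition with a homogeneous $R$-linear map in any of the three variables preserves tameness. So both complexes are DG functors of each variable, and they take homotopy equivalences to homotopy equivalences.

We may therefore assume that all terms of $U,U',U''$ are finitely generated. Then every map $f$ is tame. Indeed, (T1) holds because $U^j$ is finitely generated. If $f$ has degree $r$, then $f^{(m)}$ has coefficients in $(U'')^{m+r}$, which gives (T2).
\end{proof}

By the lemma, $\mu$ and $\delta$ are represented by tame chain maps
$$s:M\to K,\qquad t:K\to M.$$
The map $t$ is bounded, by (T1). Let $e:M\to M$ be a chain map \emph{of $A$-$A$-bimodules} representing $\delta\mu$. It is bounded too. The tame maps $e-ts$ and $s-se$ are null-homotopic, the second one because $\mu\delta=\id$. Applying the lemma again, we find tame maps $h,g$ of degree $-1$ with
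\begin{equation}\label{eq:basic}
\partial s=0,\qquad s-se-\partial g=0,\qquad \partial h+ts=e.
\end{equation}

\subsection{Summing at the two ends}

We now modify $s$ so that it has coefficients in a finite subalgebra.

\begin{proof}[Proof of Proposition \ref{prop:key}]
Choose an integer $c\geq1$ with the following properties: the differential of $M$ changes positions by at most $c$; the shifts of $e$ and $t$ lie in $[-c,c]$; the element $\xi\in M$ lies in positions $[-c,c]$. Then $\partial$ changes shifts by at most $c$, and the image of $t$ lies in positions $[-c,c]$. By (T1), we can choose $N>3c$ such that
\begin{equation}\label{eq:N}
h^{(m)}|_{M_j}=0\quad\text{whenever }|j|\leq3c\text{ and }|m|\geq N-2c.
\end{equation}

\emph{Step 1: truncation.} For $f=s,g,h$, write $f=f_-+f_0+f_+$, where the three summands collect the shifts $m<-N$, $|m|\leq N$ and $m>N$. The maps $f_0$ are bounded. Put
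$$b_\pm=\partial s_\pm,\qquad u_\pm=s_\pm-s_\pm e-\partial g_\pm,\qquad q_\pm=\partial h_\pm+ts_\pm.$$
The shifts of $b_+,u_+,q_+$ are at least $N-c$. By \eqref{eq:basic}, these maps can also be expressed through $e$ and the truncations $f_-+f_0$, which shows that their shifts are at most $N+c$. Similarly, the shifts of $b_-,u_-,q_-$ lie in $[-N-c,-N+c]$. So all six maps are bounded. The maps $b_\pm$ are closed of degree $1$, and the other four have degree $0$. From \eqref{eq:basic} we get
\begin{equation}\label{eq:trunc}
\begin{gathered}
\partial s_0=-b_+-b_-,\qquad \partial u_\pm=b_\pm-b_\pm e,\\
\partial q_\pm=tb_\pm,\qquad \partial h_0=e-ts_0-q_+-q_-.
\end{gathered}
\end{equation}

\emph{Step 2: the two ends do not interact.} We claim that
\begin{equation}\label{eq:vanish}
b_+t=0,\qquad b_+q_-=0.
\end{equation}
The first equality holds because $b_+$ vanishes in positions $[-c,c]$. The shifts of $b_+q_-:M\to K$ lie in $[-2c,2c]$, so this map vanishes outside the positions $[-2c,2c]$. On the other hand, $h_-$ and $s_-$ vanish in positions $[-3c,3c]$, by \eqref{eq:N} and because $N>3c$. Hence $q_-$ vanishes in positions $[-2c,2c]$. This proves \eqref{eq:vanish}.

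Put $v_+=u_+-b_+h_0$. This is a bounded map $M\to K$ of degree $0$. By \eqref{eq:trunc} and \eqref{eq:vanish},
\begin{equation}\label{eq:v}
\partial v_+=b_+-b_+e+b_+(e-ts_0-q_+-q_-)=b_+-b_+q_+.
\end{equation}
Moreover, all shifts of $v_+$ are greater than $c$. This is clear for $u_+$. The shifts of $b_+h_0$ are at least $-c$. By \eqref{eq:N}, the map $h_0$ takes the positions $[-c,c]$ to positions of absolute value less than $N-c$, where $b_+$ vanishes. So $b_+h_0$ has no shifts in $[-c,c]$.

\emph{Step 3: the geometric series.} For $r\geq0$, the shifts of $v_+q_+^r:M\to K$ are greater than $c+r(N-c)$. In particular, $v_+q_+^rt=0$ for all $r\geq 0$. Since $\partial q_+=tb_+$, the Leibniz rule and \eqref{eq:v} give
$$\partial(v_+q_+^r)=b_+q_+^r-b_+q_+^{r+1}.$$
In any given position, both $v_+q_+^r$ and $b_+q_+^r$ vanish for large $r$. Hence
$$\tilde s_+=\sum_{r\geq0}v_+q_+^r$$
is a well-defined map $M\to K$. It vanishes in positions $[-c,c]$, and $\partial\tilde s_+=b_+$. Exchanging the two signs in Steps 2 and 3, we obtain in the same way a bounded map $v_-$ and a map $\tilde s_-=\sum_r v_-q_-^r$ which vanishes in positions $[-c,c]$ and satisfies $\partial\tilde s_-=b_-$. By \eqref{eq:trunc},
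$$\tilde s=\tilde s_-+s_0+\tilde s_+:M\to K$$
is a chain map, and $\tilde s(\xi)=s(\xi)$.

The five maps $s_0,v_\pm,q_\pm$ are bounded, so they have coefficients in one finite subalgebra $B\supset B_0$. Since $B$ is closed under multiplication, $\tilde s$ has coefficients in $B$ as well. Therefore $\varepsilon\tilde s$ restricts to a chain map of right $B_0$-modules
$$\rho:A\otimes_{B_0}P=A\otimes L\otimes B_0\longrightarrow B.$$
The source is quasi-isomorphic to $A$, with $\xi$ corresponding to $1$. The cocycle $\rho(\xi)=\varepsilon s(\xi)$ is cohomologous to $1$ in $A$. After enlarging $B$, it is cohomologous to $1$ in $B$.
\end{proof}

This completes the proof of Theorem \ref{th:main}.

\section{Coherent sheaves and matrix factorizations}\label{sec:coh}

All stacks in this section are of finite type over $k$ and have affine diagonal. For such a stack $\Db(\cX)=D^b(\Coh\cX)$, and being separated is the same as having finite diagonal. We put $\cA=\Db(\cX)$.

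\subsection{Separatedness and smoothness}

\begin{prop}\label{prop:sep}
If $\cA$ is smooth, then $\cX$ is separated.
\end{prop}

\begin{proof}
Let $p:T\to\cX$ be a smooth surjection from an affine scheme. The morphism $p$ is affine. Extending scalars along $p^*:\cA\to\Db(T)$, we obtain from $\Delta_\cA$ a perfect bimodule over $\Db(T)$. Its value at $(\cO_T,\cO_T)$ is $\Hom(\cO_T,p^*p_*\cO_T)$, where $p_*$ is the right adjoint of $p^*$ on the ind-completions. The ind-object $p_*\cO_T$ is the system of coherent subsheaves of the usual direct image. So this value is $\cO(T\times_\cX T)$.

The value of a representable bimodule at $(\cO_T,\cO_T)$ has the form $\bR\Hom(\cO_T,F)\otimes\bR\Hom(G,\cO_T)$. Its cohomology groups are finitely generated over $\cO(T\times T)$. The same then holds for all perfect bimodules. Hence the affine morphism $T\times_\cX T\to T\times T$ is finite, and so is the diagonal of $\cX$.
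\end{proof}

Until the end of Subsection \ref{ssec:hfp} we assume that $\cX$ is separated. We use the Keel--Mori theorem in the following form, see \cite{KM} and \cite[Section 6]{Ry}. There is a proper quasi-finite morphism $\pi:\cX\to S$ to a separated algebraic space of finite type, and there is an \'etale surjection $j:U\to S$ from an affine scheme, such that $\cX_U=\cX\times_SU$ has a finite flat cover $p:V\to\cX_U$ by an affine scheme.

The vector bundle $(p_*\cO_V)^\vee$ corepresents the exact faithful functor $\Gamma(V,p^*-)$. So it is a projective generator, and
\begin{equation}\label{eq:Lambda}
\Coh\cX_U\simeq\fmod\Lambda
\end{equation}
for an $\cO(U)$-algebra $\Lambda$ which is finitely generated as a module.

\begin{lemma}\label{lem:bc}
1) Let $S'\to S$ be a separated \'etale morphism of finite type. Then $\cA_{S'}\simeq\Db(\cX_{S'})$.

2) Let $P$ be a separated scheme of finite type which is \'etale over a product of projective spaces. Then $\cA\otimes\Perf(P)\simeq\Db(\cX\times P)$.
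\end{lemma}

\begin{proof}
1) The category $\cA_{S'}$ is generated by the pullbacks of objects of $\cA$. The complex of morphisms between the pullbacks of $F$ and $G$ is $\bR\Gamma(S',\bR\pi_*\bR\cHom(F,G))$. So the natural functor is fully faithful, by flat base change. Let $w:\cX_{S'}\to\cX$ be the projection. A coherent sheaf $F'$ on $\cX_{S'}$ is a direct summand of $w^*w_*F'$, hence of $w^*F$ for some coherent subsheaf $F\subset w_*F'$. So the functor is essentially surjective.

2) For a product of projective spaces this is the projective bundle formula. The general case follows from 1).
\end{proof}

\begin{prop}\label{prop:smooth}
The category $\cA$ is smooth if and only if $\cA_U$ is smooth. This holds if $k$ is perfect.
\end{prop}

\begin{proof}
The category $\cA^{op}\otimes\cA$ is linear over $\Perf(S\times S)$. The pullback of $\Delta_\cA$ to $U\times U$ is a bimodule over $\cA_U$, and its value at $(j^*F,j^*G)$ is
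$$\bR\Gamma(U\times_SU,\bR\pi_*\bR\cHom(F,G)).$$
The closed subscheme $U\times_SU\subset U\times U$ is the disjoint union of the diagonal and another closed subscheme $U_2$. Accordingly, the pullback of $\Delta_\cA$ is the direct sum of $\Delta_{\cA_U}$ and a bimodule supported on $U_2$. So $\cA_U$ is smooth if $\cA$ is. The converse follows from Lemma \ref{lem:local}, applied to the \'etale surjection $(U\times U)\setminus U_2\to S\times S$.

By \cite{ELS}, if $k$ is perfect and $\Lambda$ is a $k$-algebra which is finite over its finitely generated center, then $D^b(\fmod\Lambda)$ is smooth. Together with \eqref{eq:Lambda}, this gives the last assertion.
\end{proof}

\subsection{Homotopy finiteness}\label{ssec:hfp}

\begin{proof}[Proof of Theorem \ref{th:stacks}]
By Propositions \ref{prop:sep} and \ref{prop:smooth}, it remains to show that $\cA$ is hfp when $\cX$ is separated and $\cA$ is smooth. In this case $\cA_U\simeq D^b(\fmod\Lambda)$ is smooth. The endomorphisms of a projective resolution of its generator form a DG $\cO(U)$-algebra. The cohomology groups of this algebra are $\Ext$ groups over $\Lambda$, so they are finitely generated over $\cO(U)$. By Theorem \ref{th:main}, the category $\cA_U$ is hfp.

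We now verify the condition of Lemma \ref{lem:Fredholm} for $\cA$. Let $(\cD_\alpha)$ and $M_0$ be as in that lemma, and let $M_\alpha$ be the image of $M_0$ over $\cD_\alpha$. For a scheme $P$ as in Lemma \ref{lem:bc}, the bimodule $M_\alpha$ induces a functor
$$M_\alpha:\Db(\cX\times P)=\cA\otimes\Perf(P)\to\Ind(\cD_\alpha\otimes\Perf(P)).$$
Call $G\in\Db(\cX\times P)$ \emph{good} if $M_\alpha(G)$ is compact for large $\alpha$. Good objects form a thick subcategory, and they are preserved by derived pullbacks in the variable $P$. By Lemma \ref{lem:local}, being good is \'etale local on $P$. Since $\cA$ has a generator, it suffices to show that all objects are good when $P$ is a point.

\emph{Step 1.} Choose a closed embedding $U\subset\A^n=\Spec R$. Since $S$ is separated, it induces a closed embedding $\gamma:\cX_U\to\cX\times\A^n$. We claim that all objects $\gamma_*F$ are good.

The composite $M_0\gamma_*$ is a bimodule over $\cA_U$ and $\cD_0\otimes\Perf(R)$. Let us check that it is perfect. It is enough to consider $M_0=\bR\Hom(E,-)\otimes d$, where $E\in\cA$ and $d\in\cD_0$. Then $M_0\gamma_*=\bR\Hom(j^*E,-)\otimes d$, with its natural action of $R$. After forgetting this action the bimodule is representable, and since $R$ is smooth, the bimodule itself is perfect. It becomes right perfect in the colimit, because $M_0$ does. As $\cA_U$ is hfp, the claim follows from Lemma \ref{lem:Fredholm}.

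\emph{Step 2.} Let $T\subset P$ be a closed subscheme with a morphism $T\to S$. Then $\cX_T$ is a closed substack of $\cX\times P$. We claim that every coherent sheaf $G$ on $\cX_T$ is good.

Locally on its source, the \'etale surjection $T\times_SU\to T$ is the restriction of an \'etale morphism to $P$. As the claim is \'etale local on $P$, we may assume that $P$ is affine and that $T\to S$ factors through $U$. Extend $T\to U\subset\A^n$ to a morphism $P\to\A^n$, and let $i:\cX\times P\to\cX\times\A^n\times P$ be the embedding given by its graph. Then $i_*G$ is the direct image under $\gamma\times\id$ of a coherent sheaf on $\cX_U\times P$. By Lemma \ref{lem:bc}, it lies in the thick subcategory generated by the objects $\gamma_*F\boxtimes\cO_P$. So it is good by Step 1. Hence the object
$$\bL i^*i_*G\cong\bigoplus_r G\otimes{\textstyle\bigwedge^r}(k^n)[r]$$
is good, and so is $G$.

\emph{Step 3.} Suppose in addition that $T\to S$ is proper and that $P$ is open in a projective space. Let $f:\cX_T\to\cX$ be the projection. We claim that $\bR f_*G\in\cA$ is good.

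By Step 2, for large $\alpha$ the object $M_\alpha(G)$ lies in $\cD_\alpha\otimes\Perf(P)\simeq\Perf(P)^{op}\otimes\cD_\alpha$. The corresponding functor is
$$\Perf(P)\to\Ind\cD_\alpha,\qquad E\mapsto M_\alpha(\bR f_*(G\otimes E)).$$
Since $f$ is proper and representable, $\bR f_*(G\otimes E)$ belongs to $\cA$. So this perfect bimodule becomes right perfect in the colimit. As $\Perf(P)$ is hfp, it is right perfect for large $\alpha$. Taking $E=\cO_P$ proves the claim.

\emph{Step 4.} We show that every coherent sheaf $F$ on $\cX$ is good, by noetherian induction on the image of its support in $S$. After filtering $F$, we may assume that it is a sheaf on $\cX_Z$ for an integral closed subspace $Z\subset S$. Chow's lemma \cite[IV.3.1]{Kn} gives a proper birational morphism $T\to Z$ from a quasi-projective scheme. Let $G$ be the underived pullback of $F$ to $\cX_T$. Then $\bR f_*G$ is good by Step 3. The cone of $F\to\bR f_*G$ is supported over a proper closed subset of $Z$, so it is good by induction. Hence $F$ is good.
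\end{proof}

\subsection{Matrix factorizations}

We regard $\Z/2$-graded DG categories as DG categories over $k[u^{\pm1}]$, where $\deg u=2$. Let $D^{abs}_{coh}(Y,W)$ be the absolute derived category of coherent matrix factorizations \cite{EP}. The following extends \cite[Theorem 1.5]{Ef1}.

\begin{cor}\label{cor:MF}
Let $Y$ be a separated scheme of finite type over a perfect field $k$, and let $W\in\cO(Y)$. Then $D^{abs}_{coh}(Y,W)$ is hfp over $k[u^{\pm1}]$ if and only if it is smooth over $k[u^{\pm1}]$. This is the case if the reduced generic fiber of $W:Y\to\A^1$ has a stratification by schemes smooth over $k(\A^1)$.
\end{cor}

\begin{proof}
Smoothness under the stated condition is \cite[Theorem 7.7]{Ef1}. It remains to show that $\cB=D^{abs}_{coh}(Y,W)$ is hfp if it is smooth. By Kn\"orrer periodicity, which follows from \cite[Proposition A.5]{Ef1}, we may replace $(Y,W)$ by $(Y\times\A^2,W+z_1z_2)$. So we may assume that $W$ is not a zero divisor.

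Let $i:Y_0\to Y$ be the zero fiber. By \cite[Theorem 2.7]{EP}, the $k$-linear category $\cB$ is the quotient of $\Db(Y_0)$ by the subcategory generated by $\bL i^*\Db(Y)$. This subcategory has one generator. So $\cB$ is hfp over $k$, by Theorem \ref{th:stacks}.

Lemma \ref{lem:Fredholm} holds over $k[u^{\pm1}]$ with the same proof. Since $k[u^{\pm1}]$ is smooth over $k$, a perfect bimodule over $\cB^{op}\otimes_{k[u^{\pm1}]}\cD$ remains perfect over $\cB^{op}\otimes\cD$. Being right perfect does not depend on the base ring. So the condition of that lemma over $k$ implies the condition over $k[u^{\pm1}]$.
\end{proof}

\section{Smooth categorical compactifications}\label{sec:comp}

\subsection{The finiteness obstruction}

For a bimodule $N$ over $\cB$, let $\Gl(\cB,N)$ be the semi-orthogonal gluing of two copies of $\cB$ along $N$. A functor $\Gl(\cB,N)\to\cD$ consists of two functors $\phi_1,\phi_2:\cB\to\cD$ and a morphism of bimodules $N\to\Hom_\cD(\phi_1-,\phi_2-)$, see \cite[Section 4]{Ef1}. For $N=\Delta_\cB$, such a morphism is a natural transformation $\phi_1\to\phi_2$. If $\cB$ has a generator, then requiring a natural transformation to be invertible amounts to passing to the quotient by one object, namely by its cone on the generator.

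The following criterion is due to Efimov \cite{Ef3}. The proof given here imitates Mather's mapping torus argument for finitely dominated spaces \cite{Ma}.

\begin{prop}\label{prop:Wall}
Let $\Phi:\cC\to\cA$ be a functor from a smooth and proper category to an hfp category. Suppose that $[\Delta_\cA]$ lies in the image of $K_0(\cC^{op}\otimes\cC)\to K_0(\cA^{op}\otimes\cA)$. Then $\Phi$ factors through a smooth categorical compactification $\cC'\to\cA$, where $\cC'$ is obtained from copies of $\cC$ and $\Perf(k)$ by iterated gluing along perfect bimodules.
\end{prop}

\begin{proof}
Replacing $\cC$ by $\cC\times\Perf(k)$, we may assume that $\Phi$ takes a generator to a generator. So it is given by a morphism of DG algebras $C\to A$. For a category $\cB$ with a functor from $\cC$, let $K_\cC(\cB)\subset K_0(\cB^{op}\otimes\cB)$ be the image of $K_0(\cC^{op}\otimes\cC)$. Call $\cB$ \emph{compactified} if the functor $\cC\to\cB$ has a factorization as in the statement. We will repeatedly use the following observation.

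\smallskip
$(*)$ \emph{If $\cB$ is compactified and $N$ is a perfect bimodule with $[N]\in K_\cC(\cB)$, then every quotient of $\Gl(\cB,N)$ by finitely many objects is compactified.}
\smallskip

Here $\cC$ maps to the first copy of $\cB$. To prove $(*)$, let $\cC'\to\cB$ be the compactification. Then $\cC'^{op}\otimes\cC'\to\cB^{op}\otimes\cB$ is a localization up to direct summands. By Thomason's classification of dense subcategories \cite{Th}, the bimodule $N$ lifts to a perfect bimodule $N'$ over $\cC'$. The category $\Gl(\cC',N')$ is smooth and proper. By \cite[Lemma 5.4]{Ef1} and its proof, the functor $\Gl(\cC',N')\to\Gl(\cB,N)$ is a localization up to direct summands, with kernel generated by two copies of the kernel of $\cC'\to\cB$. Finally, for every object $E$ of the target, $E\oplus E[1]$ lifts to the source, so we can add it to the kernel.

\emph{Step 1.} Since $C$ and $A$ are hfp, $A$ is a homotopy retract, under $C$, of a DG algebra $B$ obtained from $C$ by adjoining finitely many free variables. We show by induction on the number of variables that $B$ is compactified and that $[\Delta_B]\in K_\cC(B)$. This is clear for $B=C$. Let $B'=B\langle z\rangle$, and let $N=B\oplus BzB\subset B'$. Inverting the natural transformation given by $B\subset N$ turns $\Gl(B,N)$ into $B'$. Indeed, a functor out of either category is a functor out of $B$ together with a null-homotopy of the image of $dz$. The classes $[N]$ and $[\Delta_{B'}]$ differ from the images of $[\Delta_B]$ by the class of a shifted free bimodule. So the induction step follows from $(*)$.

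\emph{Step 2.} Let $\sigma:A\to B$ and $\rho:B\to A$ be morphisms under $C$ with $\rho\sigma\simeq\id$. Let $N$ be the direct sum of $\Delta_B$ and its extension of scalars along $\sigma\rho$ in the second variable. Then $[N]\in K_\cC(B)$. A functor out of $\Gl(B,N)$ consists of $\phi_1,\phi_2$ and transformations $\phi_1\to\phi_2$ and $\phi_1\to\phi_2\sigma\rho$. Inverting both, we obtain a compactified category which corepresents pairs $(\phi,\ \phi\cong\phi\sigma\rho)$. Such a pair is equivalent to the data
$$(\phi:B\to\cD,\quad \psi:A\to\cD,\quad \psi\cong\phi\sigma,\quad \phi\cong\psi\rho),$$
and hence to a pair $(\psi,\ \psi\cong\psi\rho\sigma)$. The latter is a functor out of $A$ with an automorphism. Therefore $A'=A[z^{\pm1}]$ is compactified, where $z$ is central of degree $0$.

\emph{Step 3.} Put $N=\Cone(z-1:A'\otimes_AA'\to A')$. We have $[\Delta_{A'}]=0$, and $[A'\otimes_AA']$ is the image of $[\Delta_A]$. So $[N]\in K_\cC(A')$, by the hypothesis. Invert in $\Gl(A',N)$ the transformation given by $A'\to N$. The result corepresents functors out of $A$ together with an automorphism $z$ and a homotopy $z\simeq1$. So it is equivalent to $A$, and $A$ is compactified by $(*)$.
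\end{proof}

\subsection{The class of the diagonal}

\begin{lemma}\label{lem:G0}
Let $\cX$ be a stack of finite type with finite diagonal over a field of characteristic zero. There are a smooth proper Deligne--Mumford stack $\bar\cZ$, an open substack $\cZ\subset\bar\cZ$ and a proper representable morphism $f:\cZ\to\cX$ such that $f_*:G_0(\cZ)\to G_0(\cX)$ is surjective.
\end{lemma}

\begin{proof}
The stack $\cX$ is Deligne--Mumford. We allow $\cZ$ to be disconnected. By noetherian induction, d\'evissage and the localization sequence for $G_0$, it suffices to construct, for each integral closed substack $\cY\subset\cX$, a birational morphism $\cZ\to\cY$ of the required kind.

Apply Chow's lemma to the coarse space of $\cY$, and then apply functorial resolution of singularities \cite[Chapter 3]{Ko} to the strict transform of $\cY$. We obtain a proper representable birational morphism $\cZ\to\cY$ with $\cZ$ smooth. The coarse space of $\cZ$ is quasi-projective, since projective morphisms induce projective morphisms of coarse spaces \cite[Section 2]{BLS}. By \cite[Theorems 4.4 and 5.3]{Kr}, a smooth separated Deligne--Mumford stack in characteristic zero with quasi-projective coarse space is a locally closed substack of a smooth proper Deligne--Mumford stack. Resolving the singularities of the closure of $\cZ$ gives $\bar\cZ$.
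\end{proof}

\begin{proof}[Proof of Theorem \ref{th:comp}]
1) The category $\cA=\Db(\cX)$ is hfp by Theorem \ref{th:stacks}. By \cite[Section 4]{DG}, Serre duality and the external product give equivalences
$$\cA^{op}\otimes\cA\simeq\cA\otimes\cA\simeq\Db(\cX\times\cX),$$
under which $\Delta_\cA$ corresponds to $\Delta_*\omega_\cX$, where $\omega_\cX$ is the dualizing complex.

Take $f:\cZ\to\cX$ as in Lemma \ref{lem:G0}. Put $\cC_0=\Db(\bar\cZ)$, and let $\Phi_0:\cC_0\to\cA$ be the restriction to $\cZ$ followed by $\bR f_*$. This functor is surjective on $K_0$. Write $[\omega_\cX]=\Phi_0(a)$ with $a\in G_0(\bar\cZ)$. Then
$$[\Delta_*\omega_\cX]=(\Phi_0\otimes\Phi_0)(\Delta_*a),\qquad \Delta_*a\in G_0(\bar\cZ\times\bar\cZ)=K_0(\cC_0\otimes\cC_0).$$
By \cite{BLS}, the category $\cC_0\simeq\cC_0^{op}$ is \emph{geometric}, that is, it is an admissible subcategory of the derived category of a smooth projective variety. In particular, it is smooth and proper. So Proposition \ref{prop:Wall} applies to the functor $\cC_0\times\cC_0^{op}\to\cA$ given by $\Phi_0$ and its Serre dual.

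Let $\cC'\to\cA$ be the resulting compactification. Geometric categories are closed under gluing along perfect bimodules \cite[Theorem 4.15]{Or}. Hence $\cC'$ is an admissible subcategory of $\Db(\tilde Y)$ for some smooth projective variety $\tilde Y$. It is the quotient of $\Db(\tilde Y)$ by its orthogonal, which has a generator. Thus $\Db(\tilde Y)\to\cC'\to\cA$ is a smooth categorical compactification. It is surjective on $K_0$, because $\Phi_0$ factors through $\cC'$. By \cite{Th}, it is essentially surjective.

2) The category $\Db(\cX\times\A^1)\simeq\cA\otimes\Perf(k[x])$ is hfp by Theorem \ref{th:stacks}. The diagonal bimodule of $k[x]$ is the cone of an endomorphism of the free bimodule, so its class is zero. Hence the class of the diagonal of $\cA\otimes\Perf(k[x])$ is zero too, and Proposition \ref{prop:Wall} applies with $\cC=\Perf(k)$. An iterated gluing of copies of $\Perf(k)$ has a full exceptional collection.
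\end{proof}

\begin{thebibliography}{ELS}

\bibitem[BLS]{BLS} D.~Bergh, V.~Lunts, O.~Schn\"urer, \emph{Geometricity for derived categories of algebraic stacks}, Selecta Math. 22 (2016); arXiv:1601.04465.

\bibitem[Ch]{Ch} J.~D.~Christensen, \emph{Ideals in triangulated categories: phantoms, ghosts and skeleta}, Adv. Math. 136 (1998).

\bibitem[DG]{DG} V.~Drinfeld, D.~Gaitsgory, \emph{On some finiteness questions for algebraic stacks}, Geom. Funct. Anal. 23 (2013); arXiv:1108.5351.

\bibitem[Ef1]{Ef1} A.~I.~Efimov, \emph{Homotopy finiteness of some DG categories from algebraic geometry}, J. Eur. Math. Soc. 22 (2020); arXiv:1308.0135. Numbering follows the arXiv version.

\bibitem[Ef2]{Ef2} A.~I.~Efimov, \emph{Categorical smooth compactifications and generalized Hodge-to-de Rham degeneration}, Invent. Math. 222 (2020).

\bibitem[Ef3]{Ef3} A.~I.~Efimov, \emph{Smooth compactifications in derived non-commutative geometry}, Proceedings of the 8th European Congress of Mathematics, EMS Press, 2023.

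\bibitem[EP]{EP} A.~I.~Efimov, L.~Positselski, \emph{Coherent analogues of matrix factorizations and relative singularity categories}, Algebra Number Theory 9 (2015).

\bibitem[ELS]{ELS} A.~Elagin, V.~Lunts, O.~Schn\"urer, \emph{Smoothness of derived categories of algebras}, Mosc. Math. J. 20 (2020); arXiv:1810.07626.

\bibitem[KM]{KM} S.~Keel, S.~Mori, \emph{Quotients by groupoids}, Ann. of Math. 145 (1997).

\bibitem[Kn]{Kn} D.~Knutson, \emph{Algebraic spaces}, Lecture Notes in Math. 203, Springer, 1971.

\bibitem[Ko]{Ko} J.~Koll\'ar, \emph{Lectures on resolution of singularities}, Ann. of Math. Studies 166, Princeton University Press, 2007.

\bibitem[Kr]{Kr} A.~Kresch, \emph{On the geometry of Deligne--Mumford stacks}, Algebraic geometry (Seattle, 2005), Proc. Sympos. Pure Math. 80, Amer. Math. Soc., 2009.

\bibitem[KL]{KL} A.~Kuznetsov, V.~Lunts, \emph{Categorical resolutions of irrational singularities}, Int. Math. Res. Not. (2015).

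\bibitem[L]{L} V.~Lunts, \emph{Categorical resolution of singularities}, J. Algebra 323 (2010).

\bibitem[Ma]{Ma} M.~Mather, \emph{Counting homotopy types of manifolds}, Topology 4 (1965).

\bibitem[Or]{Or} D.~Orlov, \emph{Smooth and proper noncommutative schemes and gluing of DG categories}, Adv. Math. 302 (2016).

\bibitem[Ra]{Ra} A.~Ranicki, \emph{Finite domination and Novikov rings}, Topology 34 (1995).

\bibitem[Ry]{Ry} D.~Rydh, \emph{Existence and properties of geometric quotients}, J. Algebraic Geom. 22 (2013).

\bibitem[St]{St} The Stacks Project Authors, \emph{The Stacks Project}.

\bibitem[Th]{Th} R.~W.~Thomason, \emph{The classification of triangulated subcategories}, Compositio Math. 105 (1997).

\bibitem[To]{To} B.~To\"en, \emph{The homotopy theory of dg-categories and derived Morita theory}, Invent. Math. 167 (2007).

\bibitem[TV]{TV} B.~To\"en, M.~Vaqui\'e, \emph{Moduli of objects in dg-categories}, Ann. Sci. \'Ecole Norm. Sup. 40 (2007); arXiv:math/0503269.

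\end{thebibliography}

\end{document}
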